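\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\operatorname{RHom}}
\def\O{\mathcal O}\def\M{\mathcal M}\def\N{\mathcal N}\def\Y{\mathcal Y}
\def\F{\mathcal F}\def\L{\mathcal L}\def\U{\mathcal U}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\P{\mathbb P}

\title{K-Theoretic Descendent Series for Moduli of Sheaves on Surfaces}
\author{Claude}
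\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that K-theoretic descendent series of moduli spaces of semistable sheaves are rational, with denominator a power of $1-q$, for every smooth projective surface, every rank and every polarization. In particular, K-theoretic Donaldson invariants and arithmetic genera of Gieseker moduli spaces are polynomial in $c_2$ for large $c_2$. After blowing up the surface, we show that one half of a K-theoretic rank reduction formula vanishes. The other half is controlled by a Macdonald polynomial identity.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Descendent series in higher rank}
Fix a smooth connected complex projective surface $S$ with canonical class $K$, an ample class $H$, a rank $r\ge1$ and a line bundle $\L$. Let $\M_n$ be the derived stack of Gieseker $H$-semistable sheaves $E$ of rank $r$, with $c_2(E)=n$ and a chosen isomorphism $\det E\cong\L$. It is quasi-smooth, and the projective Gieseker--Maruyama scheme $M_n$ is a good moduli space for its classical truncation. Every K-theory class $\Phi$ therefore has an Euler characteristic $\chi(\M_n,\Phi)$. When all semistable sheaves are stable, it equals $\chi(M_n,\O^{\rm vir}\otimes\Phi_0)$, where $\Phi_0$ is the part of $\Phi$ on which the $r$-th roots of unity act trivially.

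The universal sheaf $E$ and the projection $\pi\colon\M_n\times S\to\M_n$ attach to a class $\alpha\in K(S)$ and to a line bundle $L$ the classes
\[
\tau(\alpha)=R\pi_*(E\otimes\alpha),\qquad \mu(L)=\det\tau(\O-L^{-1})^{-1}.
\]
The numbers $\chi(\M_n,\mu(L))$ are the K-theoretic Donaldson invariants of $S$. Write $\wedge^{-k}$ for the dual of $\wedge^k$. For $\alpha_i\in K(S)$ and $k_i\in\Z$, the \emph{descendent series} is
\begin{equation}\label{series}
Z(q)=\sum_{n\in\Z}q^n\,\chi\big(\M_n,\ \mu(L)\otimes\wedge^{k_1}\tau(\alpha_1)\otimes\dots\otimes\wedge^{k_l}\tau(\alpha_l)\big).
\end{equation}

For $r=1$ the moduli space is the Hilbert scheme $S^{[n]}$. Answering a question of \cite{AJLOP}, Arbesfeld \cite{A} proved in this case that $(1-q)^{\chi(\O_S)}Z(q)$ is a polynomial when $L$ is trivial and $k_i\ge0$. Our main result is that rationality holds in every rank.

\begin{Theorem}\label{main}
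For all $S,H,r,\L,L,\alpha_i,k_i$, there is an integer $e\ge0$ such that $(1-q)^eZ(q)$ is a Laurent polynomial. Changing $H$ changes $Z(q)$ by a Laurent polynomial.
\end{Theorem}

Under a positivity assumption we bound $e$ independently of the descendents. Let $\Div(a)$ be the projective scheme of effective divisors of class $a\in H^2(S,\Z)$. We count $a=0$ as effective.

\begin{Theorem}\label{pole}
Suppose that $H'\cdot(L-rK)>0$ for some ample class $H'$. Let $e(L,H')$ be the maximum of $0$ and the numbers
\[
\chi(L-a)+\dim\Div(a),\qquad a\text{ effective},\quad H'\cdot a\le\tfrac{r-1}{r}\,H'\cdot L .
\]
Then Theorem~\ref{main} holds with $e=e(L,H')$.
\end{Theorem}

\subsection{Examples}
For large $n$ the classical stack underlying $\M_n$ has the expected dimension \cite[Section~9.3]{HuL}, so the derived structure is trivial. Thus the theorems also describe ordinary Euler characteristics. The case without insertions reads as follows.

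\begin{Corollary}
On every surface and in every rank, $\chi(M_n,\O_{M_n})$ is a polynomial in $n$ for $n\gg0$.
\end{Corollary}

Let $S=\P^2$ and $L=\O(d)$. For $d\ge0$, Theorem~\ref{pole} gives the denominator $(1-q)^{\binom{d+2}{2}}$, for all ranks and all descendents. For $r\ge2$ and $-3r<d<0$, it shows that $Z(q)$ is a Laurent polynomial.

Let $L$ be trivial and let $S$ have Kodaira dimension $-\infty$. Then $H'\cdot K<0$ for some ample $H'$, and $e(L,H')=\max(0,\chi(\O_S))$. The coefficients of $Z(q)$ are eventually constant if $S$ is rational, and eventually zero otherwise.

\subsection{Comparison with earlier work}
\subsubsection{Rational surfaces}
G\"ottsche, Nakajima and Yoshioka \cite{GNY} computed the wall-crossing of rank~$2$ K-theoretic Donaldson invariants in terms of modular forms. From this, G\"ottsche and Yuan \cite{GY} and G\"ottsche \cite{G} obtained rational generating series in rank $2$ for the plane, the quadric and blowups of the plane with suitable polarizations. Rank $2$ prototypes of Propositions~\ref{polarization} and~\ref{blowup}, without descendents, appear in these papers. In higher rank, Le Potier's strange duality suggests polynomiality in $n$ for rational surfaces.

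\subsubsection{Surfaces with $p_g>0$}
In rank $2$, G\"ottsche, Kool and Williams \cite{GKW} conjectured a closed formula in terms of Seiberg--Witten invariants, which is visibly polynomial for large $n$. The higher rank conjectures of G\"ottsche and Kool \cite{GK} involve algebraic functions. Theorem~\ref{main} shows that for the line bundles $\mu(L)$ any singularities away from $q=0,1$ must cancel.

\subsubsection{Methods}
We lower the rank using pairs, following Mochizuki \cite{Mo}. We cross walls by the non-abelian localization formula of Teleman--Woodward \cite{TW} and Halpern-Leistner \cite{HL2,HL3}; see \cite{KM} for K-theoretic rank reduction on threefolds. The spaces used for blowups are those of Nakajima and Yoshioka \cite{NY}, whose virtual intersection theory is developed in \cite{KT}, and we present their flips as in \cite{To}. The main new point is that a suitable twist, depending on $n$, kills half of the wall-crossing terms, and that blowing up always makes such a twist available. Unlike \cite{A}, we do not obtain a sharp bound on the degree of the numerator when $r\ge2$.

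\subsection{Outline}
Section~\ref{sec2} reduces both theorems to Proposition~\ref{good}. Section~\ref{sec3} reduces that proposition to a statement about Hilbert schemes, Proposition~\ref{rankone}. Section~\ref{sec4} proves the latter by extending the Macdonald identity used in \cite{A} to dual tautological classes.

\section{Descendent series from blowups}\label{sec2}

\subsection{Descendents}
Euler characteristics on our stacks depend only on the restriction of a class to the classical truncation, so we may use the usual $\lambda$-ring operations. A \emph{descendent} is a formal $\Q$-linear combination $D$ of monomials
\[
\psi^{j_1}\tau(\alpha_1)\cdots\psi^{j_l}\tau(\alpha_l),\qquad j_i\in\Z\setminus\{0\},
\]
where $\psi^j$ are the Adams operations and $\psi^{-1}$ is duality. It can be evaluated on any family $E$ of perfect complexes, giving a class $D(E)$. The \emph{positive degree} of a monomial is the sum of the positive $j_i$, and its \emph{negative degree} is the sum of the remaining $|j_i|$. Their sum is the \emph{degree}. For combinations we take maxima. Products of exterior powers as in \eqref{series} are descendents. We write
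\[
\langle L;D\rangle_n=\chi(\M_n,\mu(L)\otimes D).
\]
Because the determinant is fixed, $\det\tau(\O_x)$ is trivial for every point $x$. In particular, $\mu$ is additive in $L$.

\subsection{Non-abelian localization}
We use $\Theta$-stratifications in the sense of \cite{HL1}. Ours are Harder--Narasimhan or Kempf--Ness stratifications. A stratum parametrizes filtered objects, and its \emph{centre} parametrizes the associated graded objects. The grading defines a weight decomposition of complexes on the centre.

\begin{Proposition}[{\cite{HL2,HL3}}]\label{nal}
Let $\mathcal X$ be a quasi-smooth derived stack of finite type with affine diagonal, with a $\Theta$-stratification having open stratum $\mathcal X^{ss}$ and centres $\mathcal Z$. On each centre let $\mathsf N^+$ and $\mathsf N^-$ be the parts of the tangent complex of $\mathcal X$ of positive and negative weight, so that $\mathsf N^-$ is normal to the stratum. If perfect complexes on $\mathcal X^{ss}$ and on the centres have finite-dimensional cohomology, then so do those on $\mathcal X$, and
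\[
\chi(\mathcal X,\Phi)=\chi(\mathcal X^{ss},\Phi)+\sum_{\mathcal Z}(-1)^{\rk\mathsf N^-}\chi\big(\mathcal Z,\Phi\otimes\det\mathsf N^-\otimes\Sym(\mathsf N^-\oplus(\mathsf N^+)^\vee)\big).
\]
\end{Proposition}

Only the part of weight zero contributes on a centre. Hence a stratum contributes nothing if all weights of $\Phi\otimes\det\mathsf N^-$ are negative.

Put $\nu=c_1/\rk$ and $\Delta=\nu^2/2-\ch_2/\rk$. Consider a filtration $0\to A\to E\to Q\to0$ with ranks $r_A,r,r_Q$, and put $\xi=\nu(Q)-\nu(A)$. We rescale the weights so that $A$ has weight $r_Q/r$ and $Q$ has weight $-r_A/r$. Then
\begin{gather}
\mathrm{wt}\,\mu(L)=\tfrac{r_Ar_Q}{r}\,\xi\cdot L,\label{wt}\\
\chi(A,Q)=r_Ar_Q\big(\tfrac12\xi\cdot(\xi-K)+\chi(\O_S)-\Delta(A)-\Delta(Q)\big).\label{rr}
\end{gather}
The weights of a descendent are bounded in absolute value by its degree.

For a two-term complex $\F=[V_1\to V_0]$ of rank $f$, let $\varpi\colon\Gr(\F,k)\to\mathcal X$ be the derived Grassmannian of rank $k$ quotients $W$. It is the derived zero locus of $V_1\to W$ in $\Gr(V_0,k)$. For $k=1$ the Koszul complex gives
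\begin{equation}\label{proj}
\varpi_*W^j=\Sym^j\F-(-1)^f\det\F^{-1}\otimes\Sym^{-j-f}\F^\vee,
\end{equation}
where negative symmetric powers are zero. The bundle of full flags of $W$ is a tower of such projectivizations over $\mathcal X$. So for any $k$, the pushforward of a symmetric Laurent polynomial in the roots of $W$ is a polynomial in the $\psi^j\F$ and $\det\F^{\pm1}$. This polynomial depends only on $k$, $f$ and the given Laurent polynomial.

\subsection{Change of polarization}
Let $\N_n(H)$ be defined like $\M_n$, but with slope semistability. It is an open substack of finite type in the stack of torsion-free sheaves.

\begin{Proposition}\label{polarization}
Fix $r$, $L$, a bound on $\deg D$, and a closed segment of ample classes with rational endpoints. There is a constant $\Delta_0$, depending only on these data, such that for $\Delta\ge\Delta_0$ the Euler characteristics of $\mu(L)\otimes D$ on $\M_n$ and on $\N_n(H)$ agree and are the same for all rational $H$ on the segment.
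\end{Proposition}

\begin{proof}
For fixed $n$, the stack $\N_n(H)$ is constant between finitely many rational walls. Let $H_0$ be a rational point of the segment, and let $H$ be equal or sufficiently close to $H_0$. The Harder--Narasimhan filtration for Gieseker $H$-stability stratifies $\N_n(H_0)$, and all its factors are $H_0$-semistable of the same slope. It suffices to show that no unstable stratum contributes.

The cocharacter of a filtration is a positive combination of the cocharacters of its steps $0\to A\to E\to Q\to0$. For such a step, $\det\mathsf N^-$ has weight $\chi(A,Q)$. Here $A$ and $Q$ are $H_0$-semistable and $\xi\cdot H_0=0$. By the Hodge index theorem, $-\xi^2\ge\epsilon|\xi|^2$ uniformly along the segment, for a fixed norm and some $\epsilon>0$. By the Bogomolov inequality,
\[
\Delta(E)=\tfrac{r_A}{r}\Delta(A)+\tfrac{r_Q}{r}\Delta(Q)-\tfrac{r_Ar_Q}{2r^2}\xi^2\le\Delta(A)+\Delta(Q)-\tfrac18\xi^2 .
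\]
By \eqref{wt} and \eqref{rr}, the weights of $\mu(L)\otimes D\otimes\det\mathsf N^-$ for this step are at most
$-\Delta(E)-\frac38\epsilon|\xi|^2+O(|\xi|+1)$. This is negative for all $\xi$ once $\Delta(E)$ is large.
\end{proof}

This proves the second assertion of Theorem~\ref{main}. The proof also applies on a blowup when one endpoint is the pullback of an ample class. Such a class is nef with positive square, so the Hodge index theorem, the Bogomolov inequality and local finiteness of walls remain valid. Boundedness follows from Steps 1 and 2 below.

\subsection{The blowup formula}
Let $p\colon\hat S\to S$ be the blowup at $x$, with exceptional curve $C$. On $\hat S$ we use the rank $r$ and the determinant $p^*\L$. We pull back descendents by pulling back the classes $\alpha_i$.

Every descendent is a polynomial in the symbols $\psi^j\tau(\O_S)$, whose coefficients involve only classes $\alpha$ of rank zero. Call the total degree of this polynomial, with each symbol counted once, the \emph{length}. Given $L$ and $D$, write $\equiv$ for equality of sequences for $n\gg0$, modulo finite sums of sequences $\langle L;D'\rangle_{n+s}$ on $S$ in which $D'$ has smaller length than $D$.

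\begin{Proposition}\label{blowup}
We have
\[
\langle p^*L;p^*D\rangle_n\equiv\langle L;D\rangle_n,\qquad
\langle p^*L+(r+1)C;\,p^*D\rangle_n\equiv\langle L;D\rangle_n-\langle L;D\rangle_{n-1}.
\]
\end{Proposition}

\begin{proof}
By Proposition~\ref{polarization} we may use the stacks $\N_n=\N_n(H)$ on $S$ and $\hat\N_n=\N_n(p^*H)$ on $\hat S$. For a perfect complex $E$ on $\hat S$ put $F_m=Rp_*(E(-mC))$. For $m\ge0$, let $\Y^m$ be the derived stack of those $E$ with rank $r$, determinant $p^*\L$ and $c_2=n$ for which $F_{m-1}$ and $F_m$ are torsion-free slope semistable sheaves.

\smallskip\emph{Step 1: $\Y^m=\hat\N_n$ for $m>r\Delta$.}
Let $E\in\Y^m$. The Leray spectral sequence shows that, for $i\ne0$, both $\mathcal H^i(E)(-mC)$ and $\mathcal H^i(E)(-mC+C)$ have zero derived pushforward. (For $i=-1$, use that $F_m$ and $F_{m-1}$ have no torsion.) Hence $E$ is a sheaf. Its torsion subsheaf $E_{\rm tor}$ is supported on $C$, and $p_*(E_{\rm tor}(-mC))=0$. If $E_{\rm tor}\ne0$, it follows that $\chi(E_{\rm tor})\le-m$. Then $\Delta(E/E_{\rm tor})\le\Delta-m/r<0$, contradicting the Bogomolov inequality.

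Conversely, let $E\in\hat\N_n$ and suppose that $R^1p_*(E(-jC))\ne0$ for some $j\ge m-1$. Then $E$ surjects onto $\O_C(-i)$ for some $i\ge m+1$. The kernel is semistable with negative discriminant, again a contradiction. So $E\in\Y^m$.

\smallskip\emph{Step 2: Grassmannians.}
By Orlov's decomposition \cite{O}, a family of complexes $E$ is equivalent to a family of triples $(F_m,U,\phi)$. Here $U$ is a complex of vector spaces, $\phi$ maps $U$ to the derived fibre $\F=F_m|_x$, and there is a triangle
\[
Lp^*F_m\to E(-mC)\to U\otimes\O_C(-1).
\]
Comparing first Chern classes gives $\rk U=-rm$. Twisting and pushing forward gives triangles
\[
F_m\to F_{m-1}\to U[-1]\otimes\O_x,\qquad F_{m+1}\to F_m\to\mathrm{cone}(\phi)\otimes\O_x .
\]
Suppose $F_m$ is a torsion-free sheaf. Then $F_{m-1}$ is one exactly when $U[-1]$ is a subspace of $H^{-1}(\F)=\Ext^1(\O_x,F_m)$. Likewise $F_{m+1}$ is one exactly when $\mathrm{cone}(\phi)$ is a quotient of $H^0(\F)$. Set
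\[
G_-(k)=\Gr(\F^\vee[1],k),\qquad G_+(k)=\Gr(\F,k+r).
\]
Then $\Y^m=G_-(rm)$ and $\Y^{m+1}=G_+(rm)$, both over $\N_{n+rm(m+1)/2}$. In particular, $\Y^0=\N_n$.

The line bundle $\det\F$ is trivial, and $\mu(p^*L+\ell C)=\mu(L)\otimes(\det U)^\ell$. Also $(p^*D)(E)=D(F_0)$. In K-theory, $F_{m'}-F_m$ is $\O_x$ times an integer combination of $U$ and $\F$. This difference does not affect $\tau(\alpha)$ when $\alpha$ has rank zero, and $\F=\tau(\O_x)$ is itself of this type. Fix $\ell\in\{0,r+1\}$ and put
\[
y(m,m')=\chi\big(\Y^m,\mu(p^*L+\ell C)\otimes D(F_{m'})\big).
\]
Pushing forward from the Grassmannian by \eqref{proj}, we get
\begin{equation}\label{model}
y(m,m')\equiv y(m,m'')\qquad\text{for fixed }m,m',m''.
\end{equation}

\smallskip\emph{Step 3: flips.}
Write $\F=[V_1\to V_0]$ with $\rk V_1\ge k$. Consider the derived stack of factorizations $V_1\to V\to V_0$ of this map with $\rk V=\rk V_1-k$, and put $U=[V_1\to V]$. The first map is surjective on the open substack $G_-(k)$, and the second is injective on $G_+(k)$. The rank of either map defines a Kempf--Ness stratification, with centres $G_\pm(k+j)\times BGL_j$ for $j\ge1$.

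On a centre $V=V'\oplus J$ with $\rk J=j$. Give $J$ weight $1$. The moving part of the tangent complex consists of $\Hom(V_1-V',J)$, of weight $1$ and rank $j(k+j)$, and $\Hom(J,V_0-V')$, of weight $-1$ and rank $j(k+r+j)$. These are the normal complexes for the first and second stratification respectively. By Proposition~\ref{nal}, $\chi(G_-(k),\Phi)=\chi(G_+(k),\Phi)$ if for each $j\ge1$ the weights $w$ of $\Phi$ satisfy
\begin{equation}\label{window}
-j(k+j)<w<j(k+r+j).
\end{equation}

\smallskip\emph{Step 4: conclusion.}
The weights of $(\det U)^\ell\otimes D(F_0)$ differ from $j\ell$ by at most $\deg D$. So there is $m_0\ge1$, independent of $n$, such that $y(m,0)$ is constant for $m\ge m_0$. By Step~1, the invariant of $\hat S$ equals $y(m_0,0)$.

The class $(\det U)^\ell\otimes D(F_m)$ has weight exactly $j\ell$. So $y(m+1,m)=y(m,m)$ for $m\ge1$, and also for $m=0$ if $\ell=0$. Together with \eqref{model}, this proves the first formula. It reduces the second to the computation of $y(1,0)$ for $\ell=r+1$.

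In that case \eqref{window} fails only for $j=1$, where $w$ equals the upper bound. Proposition~\ref{nal} gives
\[
y(0,0)=y(1,0)+(-1)^{r+1}\chi\big(G_+(1),\mu(L)\otimes(\det U)^r\otimes D(F_0)\big).
\]
By \eqref{window} we may replace $G_+(1)$ with $G_-(1)$. This stack parametrizes sequences $0\to F_0\to F'\to W\otimes\O_x\to0$ with $F'$ torsion-free and $W$ a line. It is therefore also $\Gr(F'|_x,1)$ over $\N_{n-1}$, and $\det U=W^{-1}$. Modulo smaller length we may replace $D(F_0)$ with $D(F')$. Since $\varpi_*W^{-r}=(-1)^{r+1}$ by \eqref{proj}, we obtain $y(1,0)\equiv\langle L;D\rangle_n-\langle L;D\rangle_{n-1}$.
\end{proof}

\subsection{From the positive case to a general surface}
The following special case of Theorem~\ref{pole} is proved in Section~\ref{sec3}.

\begin{Proposition}\label{good}
Suppose that $S$ has Picard number at least $2$ and that $H\cdot(L-rK)>0$. Then $(1-q)^{e(L,H)}\sum_nq^n\langle L;D\rangle_n$ is a Laurent polynomial for every descendent $D$.
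\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
If the theorem holds for $\hat S$ and $p^*L+(r+1)C$, then it holds for $S$ and $L$. This follows from the second formula of Proposition~\ref{blowup} by induction on the length.

Let $A$ be very ample. Blow up the $j^2A^2$ base points of a general pencil in $|jA|$, and replace $L$ by $\hat L=L+(r+1)\sum C_i$. The blowup embeds in $S\times\P^1$, so $\hat H=(j+1)A-\sum C_i$ is ample. Its canonical class is $\hat K=K+\sum C_i$, and
\[
\hat H\cdot(\hat L-r\hat K)=(j+1)A\cdot(L-rK)+j^2A^2 .
\]
This is positive for large $j$, so Propositions~\ref{polarization} and~\ref{good} apply.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pole}]
Blow up one point, and let $\hat H=p^*H'-\epsilon C$ with $\epsilon>0$ small and rational. Then $\hat H\cdot(p^*L-r\hat K)>0$. Let $\hat a$ be effective and put $a=p_*\hat a$. We have $\chi(p^*L-\hat a)\le\chi(L-a)$ and $\dim\Div(\hat a)\le\dim\Div(a)$. If $p^*H'-\epsilon_0C$ is nef, we also have $\hat H\cdot\hat a\ge(1-\epsilon/\epsilon_0)H'\cdot a$. As $H'\cdot a$ takes discrete values, it follows that $e(p^*L,\hat H)\le e(L,H')$ for small $\epsilon$. Now apply Proposition~\ref{good} on $\hat S$, the first formula of Proposition~\ref{blowup}, and induction on the length.
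\end{proof}

\section{Rank reduction}\label{sec3}

\subsection{Descendents in families}
A \emph{base} is a stack $T=T_0\times B\mathbb G_m^j$, where $T_0$ is a quasi-smooth derived scheme with projective truncation. For a line bundle $\L$ on $T\times S$, let $\M_T(\rho,\L,\sigma)$ be the derived stack over $T$ of Gieseker semistable sheaves with rank $\rho$, Euler characteristic $\sigma$ and determinant identified with $\L$. Descendents over $T$ are defined as before, with $\alpha_i\in K(T\times S)$ and coefficients in $K(T)_\Q$. For $u\in K(T\times S)$ of rank zero, put $\mathsf L(u)=\det\tau(u)^{-1}$. Its weight is given by \eqref{wt}, with $L$ replaced by the first Chern class of $u$ on a fibre.

The rank one input is the following statement, proved in Section~\ref{sec4}. Here $\pi$ denotes projection to $T$.

\begin{Proposition}\label{rankone}
Let $T$ be a projective scheme, $\U$ a line bundle on $T\times S$, and $D$ a descendent over $T$ of degree at most $k$. Evaluate $D$ on the universal ideal sheaf of $S^{[N]}$, and let $\U_{(N)}$ be the norm of $\U$ along the universal subscheme. Then
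\[
\sum_Nq^N\ch R\pi_*(\U_{(N)}\otimes D)=P(q)\sum_Nq^N\ch\Sym^NR\pi_*\U
\]
for a polynomial $P\in H^*(T,\Q)[q]$ of degree at most $k$.
\end{Proposition}

\subsection{The twist}
We assume the hypotheses of Proposition~\ref{good} and put $e=e(L,H)$. We must show, for large $n$, that the function $i\mapsto\langle L;D\rangle_{n-i}$ on $\{0,\dots,e\}$ has vanishing $e$-th difference. Asymptotic notation refers to $n\to\infty$ and is uniform in all walls and terms that occur. Put
\[
h=H/\sqrt{H^2},\qquad \gamma=h\cdot(L-rK)/2r>0 .
\]

We choose a divisor $m$, depending on $n$, so that the invariants $c=c_1(E(m))$, $t=c\cdot h$ and $\sigma_0=\chi(E(m))$ of a sheaf $E\in\M_n$ satisfy
\begin{equation}\label{twist}
t\to\infty,\qquad c=th+o(t),\qquad\sigma_0=\gamma t+o(t).
\end{equation}
To do this, take a divisor $G$ with $G\cdot H=0$ and $G^2<0$, and put $m=sH+s'G$. Then $t$ does not depend on $s'$, and
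\[
\sigma_0-\gamma t=\tfrac r2(s^2H^2+s'^2G^2)-n+(\text{a fixed affine function of }s,s').
\]
With $s'=0$, take the least $s>0$ for which this is positive. Its value is then $O(s)$. Now increase $s'$ until it becomes negative. This happens for $s'=O(\sqrt s)$, and the value is then $O(\sqrt s)$. This gives \eqref{twist}.

A \emph{term of rank $\rho$} is a function
\[
i\longmapsto\chi\big(\M_T(\rho,\L,\sigma+i),\ \mathsf L(u)\otimes D\big),\qquad 0\le i\le e,
\]
whose data do not depend on $i$ and satisfy the following conditions.
\begin{enumerate}
\item Over the classical truncation of $T_0$ there is a family of effective divisors $\mathcal C$, of class $a=O(1)$, such that $\det u$ restricts to $L(-\mathcal C)$. On fibres, $c_1(\L)=c-a$.
\item The descendent $D$ has negative degree $O(1)$ and positive degree at most $k$, where
\begin{equation}\label{inv}
0\le k\le c\cdot(L-a)-\tfrac\rho r\,c\cdot L-\rho(\sigma-\sigma_0)+O(1),\qquad\sigma\ge\sigma_0-O(1).
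\end{equation}
\end{enumerate}
The implied constants may depend on $\rho$. Note that $k$ and $\sigma$ are $O(t)$.

Twisting by $m$ preserves slope semistability, discriminants and degrees of descendents. By Proposition~\ref{polarization}, the function $i\mapsto\langle L;D\rangle_{n-i}$ is therefore a term of rank $r$, with $T$ a point, $a=0$ and $\sigma=\sigma_0$. So Proposition~\ref{good} follows from the next two lemmas.

\begin{Lemma}\label{last}
For large $n$, every term of rank $1$ has vanishing $e$-th difference.
\end{Lemma}

\begin{Lemma}\label{step}
For large $n$, every term of rank $\rho\ge2$ is a finite sum of terms of rank $\rho-1$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{last}]
The class $a$ lies in a finite set. Dividing \eqref{inv} by $t$ shows that $h\cdot a\le\frac{r-1}{r}h\cdot L$ for large $n$. Hence $e\ge\chi(L-a)+\dim\Div(a)$.

The moduli stack is $T\times S^{[N]}$, with $E=I_Z\otimes\L$ and $N=\chi(c-a)-\sigma-i\sim t^2/2$. Up to a class from $T$, the first Chern class of $\mathsf L(u)$ is that of $\U_{(N)}$, where $\U=L(-\mathcal C)$. Taking $\mathbb G_m^j$-invariants leaves a descendent over $T_0$ of degree $O(t)$. By Riemann--Roch, Euler characteristics on $T_0$ depend only on Chern characters. So we may apply Proposition~\ref{rankone}.

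The complex $R\pi_*\U$ has rank $\chi(L-a)$ and is pulled back from $\Div(a)$. We have
\[
\sum_Nq^N\ch\Sym^NR\pi_*\U=(1-q)^{-\chi(L-a)}\exp\Big(\sum_{d\ge1}\ch_d(R\pi_*\U)\sum_{j\ge1}j^{d-1}q^j\Big).
\]
The inner sum is a polynomial of degree at most $d$ divided by $(1-q)^d$. Thus multiplying this series by $(1-q)^e$ gives a polynomial of bounded degree. It follows that $(1-q)^e$ times the generating series of our Euler characteristics over all $N$ is a polynomial of degree $O(t)$. Its coefficients at $N\sim t^2/2$ vanish.
\end{proof}

\subsection{Pairs}
We turn to Lemma~\ref{step}. Fix a term of rank $\rho\ge2$ and a value of $i$. Write $\M=\M_T(\rho,\L,\sigma+i)$, $\Phi=\mathsf L(u)\otimes D$, $c'=c-a$ and $L'=L-a$.

A \emph{pair} consists of a torsion-free sheaf $E$ with these invariants and determinant $\L$, a line $\Lambda$, and a nonzero map $s\colon\Lambda\otimes\O_S\to E$. The tangent complex of the derived stack of pairs, relative to $T$, has class
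\[
\RHom(E,E)_0[1]+\RHom(\Lambda\otimes\O_S,E)-\O .
\]
This stack is quasi-smooth. Indeed, the only other cohomology that could occur is the cokernel of $\Ext^2(E,E)_0\to H^2(E)$. The Serre dual map sends $\phi\in\Hom(E,K)$ to $s\phi$ modulo $H^0(K)\cdot\mathrm{id}$. It is injective because $s\phi$ has rank $1<\rho$ when $\phi\ne0$.

Let $\delta\ge0$ be a rational polynomial of degree at most $1$, with polynomials ordered by their values at infinity. A pair is $\delta$-semistable if
\[
\frac{P_A+\varepsilon_A\delta}{\rk A}\le\frac{P_E+\delta}{\rho}\qquad\text{for all }0\ne A\subset E .
\]
Here $P$ is the Hilbert polynomial, and $\varepsilon_A$ is $1$ if $A$ contains the image of $s$ and $0$ otherwise. We recall the standard theory \cite{Mo,W}. The stack $\mathcal P_\delta$ of $\delta$-semistable pairs is of finite type. It changes at finitely many critical values of $\delta$, and between them it is proper over $T$. It is empty for large $\delta$, when the saturation of $s$ destabilizes.

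For large $n$, semistable sheaves have $H^2(E)=0$ and $\sigma+i>0$. Hence $\mathcal P_0=\Gr(\tau(\O)^\vee,1)$ over $\M$, and $\chi(\mathcal P_0,\Phi)=\chi(\M,\Phi)$ by \eqref{proj}.

At a critical value, the Harder--Narasimhan filtrations for the two neighbouring chambers give two stratifications of $\mathcal P_\delta$. At $\delta=0$ we use only the upper chamber. The centres parametrize sums $(E_1,\Lambda,s)\oplus E_2$ with summands of equal reduced $\delta$-polynomial. The pair $E_1$ is stable in the chosen chamber, and $E_2$ is Gieseker semistable. Let $r_1,r_2$ be their ranks. The moving part of the tangent complex is the sum of
\[
\mathsf N_{12}=\RHom(E_1,E_2)[1]+\RHom(\Lambda\otimes\O_S,E_2),\qquad\mathsf N_{21}=\RHom(E_2,E_1)[1].
\]
Write $\eta_{12}$ and $\eta_{21}$ for their ranks. For the upper chamber $E_1$ is the subobject and $\mathsf N^-=\mathsf N_{12}$. For the lower chamber $E_2$ is the subobject and $\mathsf N^-=\mathsf N_{21}$. Summing Proposition~\ref{nal} over the critical values gives
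\begin{equation}\label{wc}
\chi(\M,\Phi)=\sum(\text{upper contributions})-\sum(\text{lower contributions}).
\end{equation}

On both kinds of centre we now give $E_1$ and $\Lambda$ the weight $-r_2/\rho$, and $E_2$ the weight $r_1/\rho$. Then, with $w$ running over the weights of $\Phi$,
\begin{equation}\label{crit}
\begin{aligned}
&\text{an upper contribution vanishes if all }w>-\eta_{12},\\
&\text{a lower contribution vanishes if all }w<\eta_{21}.
\end{aligned}
\end{equation}

\subsection{Proof of Lemma~\ref{step}}

\subsubsection{Walls with $r_1\ge2$}
Put $d_j=c_1(E_j)\cdot h$ and $z_j=\ch_2(E_j)$, and let $\theta=d_2/r_2$. Let $y$ be the length of the component of $c_1(E_2)$ in the negative definite space $h^\perp$. Since $\delta\ge0$, we have $\theta\ge t/\rho-O(1)$.

Semistability of the pair $E_1$ implies that its subsheaves have slope at most $\theta$. It also implies that a torsion-free quotient in which $s$ becomes zero has slope at least $\theta$. The saturation of $s$ has nonnegative degree, so $d_1\ge(r_1-1)\theta$. A semistable quotient in which $s$ survives has nonnegative slope, so all Harder--Narasimhan slopes of $E_1$ lie in $[0,\theta]$. The Bogomolov inequality and the Hodge index theorem now give
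\[
z_1\le\tfrac12d_1\theta,\qquad z_2\le\tfrac12d_2\theta .
\]

Since $\sigma=O(t)$, we have $z_1+z_2=O(t)$. By Riemann--Roch, each of $\eta_{12},\eta_{21}$ has the form
\[
c_1(E_1)\cdot c_1(E_2)-\kappa z_2+O(t+y),
\]
with $\kappa=r_1-r_2-1$ and $\kappa=r_1-r_2$ respectively. In both cases $-r_2\le\kappa\le r_1-1$. If $\kappa\ge0$, then $\kappa z_2\le\frac12(r_1-1)\theta d_2\le\frac12d_1d_2$. If $\kappa<0$, then $\kappa z_2=|\kappa|z_1+O(t)\le\frac12d_1d_2+O(t)$.

By \eqref{twist}, $c_1(E_1)\cdot c_1(E_2)=d_1d_2+y^2+o(t)y$. Moreover $d_1d_2\ge\theta^2$, because $r_1\ge2$. Therefore
\[
\eta_{12},\ \eta_{21}\ \ge\ \frac{t^2}{2\rho^2}+y^2-o(t)y-O(t+y).
\]
The weights of $\Phi$ are $O(t+y)$. By \eqref{crit}, these walls contribute nothing for large $n$.

\subsubsection{Lower contributions with $r_1=1$}
Now $E_1=I_{Z}(b)$, where $b$ is effective and $Z$ has some length $n_1\ge0$. Riemann--Roch gives
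\begin{align}
\eta_{12}&=b\cdot c'-\tfrac{\rho+1}{2}b^2-\tfrac{\rho-1}{2}b\cdot K+(\rho-1)n_1,\label{e12}\\
\eta_{21}&=b\cdot c'-\tfrac\rho2\,b\cdot(b-K)+(\rho-2)n_1-(\sigma+i)-c'\cdot K+\chi(\O_S).\label{e21}
\end{align}
As $b$ is effective and $h$ is ample, $|b|=O(b\cdot h)$. As $\delta\ge0$, we have $b\cdot h\le c'\cdot h/\rho\le t/\rho$. Hence
\begin{equation}\label{best}
b\cdot c'=(b\cdot h)(t+o(t)),\qquad b^2\le(b\cdot h)^2\le(b\cdot h)\,t/\rho .
\end{equation}

By \eqref{wt}, the line bundle $\mathsf L(u)$ has weight $(b-c'/\rho)\cdot L'$. The weights of $D$ are at most $k/\rho+O(1)$. So every weight $w$ of $\Phi$ satisfies
\[
\eta_{21}-w\ \ge\ \Big[b\cdot c'-\tfrac\rho2\,b\cdot(b-K)-b\cdot L'\Big]+\Big[\frac{c\cdot L'-k}{\rho}-\sigma-c\cdot K\Big]-O(1).
\]
The first bracket is nonnegative for large $n$, by \eqref{best}. By \eqref{inv} and \eqref{twist}, the second is at least
\[
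\tfrac1r\,c\cdot(L-rK)-\sigma_0-O(1)=\gamma t+o(t).
\]
Thus all lower contributions vanish. This is the purpose of the twist \eqref{twist}.

\subsubsection{Upper contributions with $r_1=1$}
By \eqref{e12} and \eqref{best}, $\eta_{12}\ge(b\cdot h)t/5+n_1$ for large $n$. The weights of $\Phi$ are $O(t)$. By \eqref{crit}, only $b=O(1)$ and $n_1=O(t)$ contribute. Conversely, each such $(b,n_1)$ determines a value $\delta>0$, so it occurs in \eqref{wc} whenever its centre is nonempty.

Let $R$ be the derived scheme of rank one torsion-free sheaves with invariants $(b,n_1)$, together with a nonzero section. Its truncation is projective. It is quasi-smooth because $\Ext^2(E_1,E_1)\to H^2(E_1)$ is surjective. The line $\Lambda$ gives a further factor $B\mathbb G_m$, and the centre is
\[
\M_{T'}\big(\rho-1,\ \L\otimes\det E_1^{-1},\ \sigma'+i\big),\qquad T'=T\times R\times B\mathbb G_m,\quad\sigma'=\sigma-\chi(b)+n_1 .
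\]
Let $\tau$ and $\mathsf L$ now refer to $E_2$. Using Serre duality for the second equality, we have
\[
\mathsf N_{12}=-\tau(E_1^\vee-\Lambda^{-1}),\qquad\mathsf N_{21}^\vee=-\tau(E_1^\vee\otimes K).
\]
Up to a line bundle from $T'$, the product $\mathsf L(u)\otimes\det\mathsf N_{12}$ is $\mathsf L(u')$, where $u'=u+E_1^\vee-\Lambda^{-1}$. The section defines a family of divisors $\mathcal B$ of class $b$, and $\det u'=L(-\mathcal C-\mathcal B)$. So condition (1) holds with $a+b$ in place of $a$.

The weight zero part of
\[
(-1)^{\eta_{12}}\,\Phi\otimes\det\mathsf N_{12}\otimes\Sym(\mathsf N_{12}+\mathsf N_{21}^\vee)
\]
has the form $\mathsf L(u')\otimes D'$ for a descendent $D'$ over $T'$. Neither \eqref{e12} nor the weight of $\mathsf L(u)$ involves $i$. Hence $D'$ is independent of $i$. Its negative degree is $O(1)$.

To bound its positive degree, consider a monomial in which the positive part of $D$ contributes degrees $k_1$ in $E_1$ and $k_2$ in $E_2$, and the symmetric algebra contributes degree $j$. Then $k_1+k_2\le k$, and having weight zero means
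\[
(b-c'/\rho)\cdot L'-\tfrac{\rho-1}{\rho}k_1+\tfrac1\rho k_2+\eta_{12}+j=O(1).
\]
Using \eqref{e12} and then \eqref{inv}, we bound its positive degree $k_2+j$ by
\begin{align*}
k_2+j&\le\tfrac{\rho-1}{\rho}k+\tfrac1\rho\,c\cdot L'-b\cdot c-(\rho-1)n_1+O(1)\\
&\le c\cdot(L-a-b)-\tfrac{\rho-1}{r}\,c\cdot L-(\rho-1)(\sigma'-\sigma_0)+O(1).
\end{align*}
Also $\sigma'\ge\sigma_0-O(1)$. So either $D'=0$ or condition (2) holds in rank $\rho-1$. This proves Lemma~\ref{step}.\qed

\section{A Macdonald identity with duals}\label{sec4}

\subsection{Plethystic notation}
We follow the conventions of \cite{A}, with $\Exp[X]=\exp\sum_{j\ge1}p_j[X]/j$. Let $t_1,t_2$ be the characters of the coordinates on $\C^2$, and put $M=(1-t_1)(1-t_2)$. For a Young diagram $\lambda$, let
\[
I_\lambda=\frac1M-\sum_{(i,j)\in\lambda}t_1^it_2^j
\]
be the character of the corresponding monomial ideal. Let $C_\lambda$ be the product of the factors $1-w$ over the cotangent weights $w$ of the Hilbert scheme at this ideal. Let $H_\lambda$ be the modified Macdonald polynomial. A bar denotes the substitution $t_i\mapsto t_i^{-1}$.

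We use three known facts. The first is the symmetry \cite[Proposition~3.1]{A}, which goes back to Mellit \cite{M} and Garsia--Haiman--Tesler \cite{GHT}:
\begin{equation}\label{sym}
\sum_\lambda\frac{H_\lambda[X]}{C_\lambda}\Exp[YI_\lambda]=\sum_\nu\frac{H_\nu[Y]}{C_\nu}\Exp[XI_\nu].
\end{equation}
The second is the Cauchy identity \cite{GHT}. Since $\bar H_\lambda[X]=H_\lambda[-X]/H_\lambda[-1]$, it can be written
\begin{equation}\label{cauchy}
\sum_\lambda\frac{H_\lambda[X]\,\bar H_\lambda[Y]}{\bar C_\lambda}=\Exp[XY/\bar M].
\end{equation}
The third is that $1/M-\bar MI_\nu\bar I_{\nu'}$ is a sum of $|\nu|+|\nu'|$ monomials. It is the character of a fibre of the Ext bundle of \cite{CO}.

\subsection{The identity}
The next formula is in the spirit of the Ext operator of \cite{CNO}.

\begin{Proposition}\label{mixed}
We have
\[
\sum_\lambda\frac{q^{|\lambda|}}{C_\lambda}\Exp[YI_\lambda+Y'\bar I_\lambda]=\sum_{\nu,\nu'}\frac{H_\nu[Y]\,\bar H_{\nu'}[Y']}{C_\nu\bar C_{\nu'}}\Exp[q\bar MI_\nu\bar I_{\nu'}].
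\]
The part of total degree $k$ in $Y,Y'$ is $\Exp[q/M]$ times a polynomial in $q$ of degree at most $k$.
\end{Proposition}

\begin{proof}
Define a bilinear form on symmetric functions in $X$ by $(H_\lambda,\bar H_{\lambda'})=\delta_{\lambda\lambda'}\bar C_\lambda$. By \eqref{cauchy}, it satisfies $(\Exp[XA],\Exp[XA'])=\Exp[\bar MAA']$. Take one copy of \eqref{sym} with $X$ replaced by $qX$, and a barred copy with $Y$ replaced by $Y'$. Pairing the two copies gives the formula. By the third fact, $\Exp[q\bar MI_\nu\bar I_{\nu'}]$ is $\Exp[q/M]$ times $|\nu|+|\nu'|$ factors linear in $q$.
\end{proof}

\subsection{Proof of Proposition~\ref{rankone}}
We may assume that $D=\prod\psi^{j_i}\tau(\alpha_i)$, with $\alpha_i$ of fixed ranks. Define the power series $P(q)$ by the asserted formula. We apply Grothendieck--Riemann--Roch and the recursion of \cite[Section~3]{EGL}, which is linear over $H^*(T)$. It expresses each homogeneous component of each coefficient of $P$ as a universal polynomial in the fibre integrals
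\[
\int_S\big(\text{monomial in }c_1(S),\ c_2(S),\ c_1(\U),\ \ch_d(\alpha_i)\big)\in H^*(T,\Q).
\]
Only monomials of total degree at least $2$, and of degree at most $2$ in the Chern classes of $S$, occur.

Take $T$ to be a projective space of large dimension, so that these integrals become numbers. They are linearly independent as functions of $(S,\U,\alpha_i)$, as the K\"unneth decomposition shows already for $S=\P^2$ and $S=\P^1\times\P^1$. They are additive under disjoint unions of surfaces. So their values on disjoint unions of toric surfaces are Zariski dense, and it suffices to treat such $S$ and $T$.

In that case all classes lift to equivariant K-theory, and $\O_T(1)$ can be treated as one more equivariant parameter. At the fixed point of $S^{[N]}$ given by diagrams $\lambda_x$ at the fixed points $x\in S$, we have
\[
\tau(\alpha)=\sum_x\alpha|_x\,I_{\lambda_x},\qquad\U_{(N)}=\prod_x(\U|_x)^{|\lambda_x|}.
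\]
By localization, the left side of Proposition~\ref{rankone} is a sum over the ways of distributing the factors of $D$ among the points $x$. Each summand is a product over $x$ of multiples of coefficients of the series in Proposition~\ref{mixed}, with $q$ replaced by $q\,\U|_x$. The degrees of these coefficients in $Y,Y'$ add up to $\deg D$. The sum is therefore a polynomial in $q$ of degree at most $k$, multiplied by
\[
\Exp\Big[q\sum_x\frac{\U|_x}{M_x}\Big]=\sum_Nq^N\Sym^NR\pi_*\U ,
\]
where $M_x$ is $M$ evaluated at the cotangent weights at $x$. Both this series and the left side have nonequivariant limits, and this series has constant term $1$. So their quotient also has a limit, and it has degree at most $k$.\qed

\begin{thebibliography}{AJLOP}
\bibitem[A]{A} N.~Arbesfeld, K-theoretic descendent series for Hilbert schemes of points on surfaces, \emph{SIGMA} 18 (2022), 078.
\bibitem[AJLOP]{AJLOP} N.~Arbesfeld, D.~Johnson, W.~Lim, D.~Oprea, R.~Pandharipande, The virtual K-theory of Quot schemes of surfaces, \emph{J. Geom. Phys.} 164 (2021).
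\bibitem[CNO]{CNO} E.~Carlsson, N.~Nekrasov, A.~Okounkov, Five dimensional gauge theories and vertex operators, \emph{Mosc. Math. J.} 14 (2014).
\bibitem[CO]{CO} E.~Carlsson, A.~Okounkov, Exts and vertex operators, \emph{Duke Math. J.} 161 (2012).
\bibitem[EGL]{EGL} G.~Ellingsrud, L.~G\"ottsche, M.~Lehn, On the cobordism class of the Hilbert scheme of a surface, \emph{J. Algebraic Geom.} 10 (2001).
\bibitem[GHT]{GHT} A.~Garsia, M.~Haiman, G.~Tesler, Explicit plethystic formulas for Macdonald $q,t$-Kostka coefficients, \emph{S\'em. Lothar. Combin.} 42 (1999).
\bibitem[G]{G} L.~G\"ottsche, Verlinde-type formulas for rational surfaces, \emph{J. Eur. Math. Soc.} 22 (2020).
\bibitem[GK]{GK} L.~G\"ottsche, M.~Kool, Virtual Segre and Verlinde numbers of projective surfaces, \emph{J. Lond. Math. Soc.} 106 (2022).
\bibitem[GKW]{GKW} L.~G\"ottsche, M.~Kool, R.~Williams, Verlinde formulae on complex surfaces: K-theoretic invariants, \emph{Forum Math. Sigma} 9 (2021).
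\bibitem[GNY]{GNY} L.~G\"ottsche, H.~Nakajima, K.~Yoshioka, K-theoretic Donaldson invariants via instanton counting, \emph{Pure Appl. Math. Q.} 5 (2009).
\bibitem[GY]{GY} L.~G\"ottsche, Y.~Yuan, Generating functions for K-theoretic Donaldson invariants and Le Potier's strange duality, \emph{J. Algebraic Geom.} 28 (2019).
\bibitem[HL1]{HL1} D.~Halpern-Leistner, On the structure of instability in moduli theory, arXiv:1411.0627.
\bibitem[HL2]{HL2} D.~Halpern-Leistner, Remarks on $\Theta$-stratifications and derived categories, arXiv:1502.03083.
\bibitem[HL3]{HL3} D.~Halpern-Leistner, Derived $\Theta$-stratifications and the $D$-equivalence conjecture, arXiv:2010.01127.
\bibitem[HuL]{HuL} D.~Huybrechts, M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.
\bibitem[KM]{KM} I.~Karpov, M.~Moreira, On the Feyzbakhsh--Thomas programme for Fano 3-folds, arXiv:2607.13982.
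\bibitem[KT]{KT} N.~Kuhn, Y.~Tanaka, A blowup formula for virtual enumerative invariants on projective surfaces, arXiv:2107.08155.
\bibitem[M]{M} A.~Mellit, Integrality of Hausel--Letellier--Villegas kernels, \emph{Duke Math. J.} 167 (2018).
\bibitem[Mo]{Mo} T.~Mochizuki, \emph{Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. 1972, Springer, 2009.
\bibitem[NY]{NY} H.~Nakajima, K.~Yoshioka, Perverse coherent sheaves on blow-up. II. Wall-crossing and Betti numbers formula, \emph{J. Algebraic Geom.} 20 (2011).
\bibitem[O]{O} D.~Orlov, Projective bundles, monoidal transformations, and derived categories of coherent sheaves, \emph{Russian Acad. Sci. Izv. Math.} 41 (1993).
\bibitem[TW]{TW} C.~Teleman, C.~Woodward, The index formula for the moduli of $G$-bundles on a curve, \emph{Ann. of Math.} 170 (2009).
\bibitem[To]{To} Y.~Toda, Derived categories of Quot schemes of locally free quotients via categorified Hall products, \emph{Math. Res. Lett.} 30 (2023).
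\bibitem[W]{W} M.~Wandel, Moduli spaces of semistable pairs in Donaldson--Thomas theory, \emph{Manuscripta Math.} 147 (2015).
\end{thebibliography}
\end{document}
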